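\documentclass[11pt,reqno]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\FB}{\mathfrak{B}}
\newcommand{\FM}{\mathfrak{M}}
\newcommand{\FS}{\mathfrak{S}}
\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\SF}{\mathsf{F}}
\newcommand{\SG}{\mathsf{G}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\Nb}{\overline{N}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ab}{ab}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\RMap}{\mathbb{R}Map}
\DeclareMathOperator{\spe}{sp}

\theoremstyle{definition}
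\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{rem*}{Remark}

\title[Quantum $K$-theory of flag bundles]
{Finiteness in all genera and functoriality \\ for the quantum $K$-theory of flag bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14N35; Secondary 14M15, 14H60, 14N15}
\keywords{quantum $K$-theory, flag bundle, virtual structure sheaf, Hodge bundle.}

\begin{document}

\begin{abstract}
Let $X \to Y$ be a bundle of partial flag manifolds, of any Lie type, over an arbitrary smooth projective variety. We give a closed formula, valid in every genus, for the push-forward of the virtual structure sheaf from stable maps to $X$ to stable maps to $Y$, once the degree along the fibers exceeds an explicit bound. It follows that the quantum $K$-theory of every $G/P$ is finite in all genera. It also follows that the big quantum $K$-product of $X$ is polynomial in the Novikov variables of the fiber, and that push-forward to $Y$ is a homomorphism of quantum $K$-rings when these variables are set equal to $1$. These results are obtained by computing the holomorphic forms on spaces of sections of flag bundles over a curve.
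\end{abstract}

\maketitle

\section{Introduction.}

Let $G$ be a semisimple algebraic group over $\BC$, with maximal torus $T$, Borel subgroup $B$, and simple roots $\alpha_i$, $i \in I$. Let $P_J \supset B$ be the parabolic subgroup attached to $J \subset I$. The small equivariant quantum $K$-ring $QK_T(G/P_J)$ of Givental and Lee \cite{Gi,Le} is now described by many explicit rules. Among them are the Chevalley formulas of Buch--Chaput--Mihalcea--Perrin \cite{BCMP3} and Kouno--Naito--Sagaki \cite{KNS}, their successors \cite{LNS,KLNS}, and the Pieri formulas of \cite{FGLX,NNS}.

Two structural facts lie behind these rules, and neither is visible from the definition. The first is \emph{finiteness}: the product is polynomial in the Novikov variables $Q_i$, although the Gromov--Witten invariants are nonzero in arbitrarily large degree \cite{BuM,BCMP1,ACT,Ka1}. The second is \emph{functoriality}: push-forward along $G/B \to G/P_J$ is a ring homomorphism if one sets $Q_j=1$ for $j \in J$. This is due to Kato \cite{Ka2}, and to Buch--Chung--Li--Mihalcea \cite{BCLM} for the map to a point. It is the means by which formulas are carried from $G/B$ to $G/P_J$ in \cite{KLNS,FGLX}. The general proofs in \cite{ACT,Ka1,Ka2} rest on zastava spaces and semi-infinite flag manifolds, and so they are tied to genus zero and to homogeneous targets.

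The aim of this paper is to derive both facts from one formula, which holds in every genus and for flag bundles over an arbitrary base. Let $Y$ be a smooth projective variety, let $E \to Y$ be a principal $G$-bundle, and set
\[
\pi : X:=E/P_J \longrightarrow Y, \qquad r:=\#(I \setminus J).
\]
Without loss of generality, $G$ is of adjoint type. Examples include the projective, Grassmann, and flag bundles of any vector bundle. We allow a torus to act on $E \to Y$, commuting with $G$, and all $K$-groups are equivariant for this torus.

A class $\gamma \in H_2(X,\BZ)$ has a degree $d(\gamma) \in X_*(T)/\sum_{j \in J}\BZ\alpha_j^\vee$ (see Section~\ref{subsec:not}). We call a degree \emph{$m$-positive} if it has a representative $\tilde d \in X_*(T)$ such that $\langle \alpha_i,\tilde d\rangle > m$ for all $i \in I$. Let $\beta \in H_2(Y,\BZ)$, and assume throughout that $\beta \ne 0$ or $2g-2+n>0$. If $\pi_*\gamma=\beta$, then stabilization and evaluation define a morphism
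\[
\Phi_\gamma : \Mb_{g,n}(X,\gamma) \longrightarrow \Nb_{g,n,\beta}:=\Mb_{g,n}(Y,\beta)\times_{Y^n}X^n .
\]
We give $\Nb_{g,n,\beta}$ the virtual structure sheaf pulled back from $\Mb_{g,n}(Y,\beta)$. Let $\BE$ be the Hodge bundle, and write $\lambda_{-1}(\BE^\vee)=\sum_k(-1)^k[\Lambda^k\BE^\vee]$. Our main result is the following.

\begin{thmintro}\label{thm:1}
If $d(\gamma)$ is $(2g+n)$-positive, then
\begin{equation}\label{eq:main}
(\Phi_\gamma)_*[\CO^{\vir}_{\Mb_{g,n}(X,\gamma)}]
=\lambda_{-1}(\BE^\vee)^{r}\cdot[\CO^{\vir}_{\Nb_{g,n,\beta}}].
\end{equation}
In particular, for all $a_1,\dots,a_n \in K(X)$,
\begin{equation}\label{eq:inv}
\langle a_1,\dots,a_n\rangle^X_{g,n,\gamma}
=\chi\Bigl(\Mb_{g,n}(Y,\beta),\ \lambda_{-1}(\BE^\vee)^r\cdot[\CO^{\vir}]\cdot\prod_{j=1}^n \ev_j^*(\pi_*a_j)\Bigr).
\end{equation}
\end{thmintro}

The bound is independent of $Y$, $E$, and $\beta$. No convexity or splitting hypothesis is made.

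For $i \in I\setminus J$, let $Q_i$ be the Novikov variable of the $i$-th Schubert line in a fiber of $\pi$, and set $\Delta:=\prod_{i \in I\setminus J}(1-Q_i)$.

\begin{thmintro}[Finiteness in all genera]\label{thm:2}
For all $g$, $n$, $\beta$, and $a_1,\dots,a_n\in K(X)$, the series
\[
\Delta\cdot\sum_{\pi_*\gamma=\beta}\langle a_1,\dots,a_n\rangle^X_{g,n,\gamma}\,Q^\gamma
\]
has only finitely many nonzero terms, and the sum of its coefficients is the right-hand side of \eqref{eq:inv}. In particular, for $X=G/P_J$, the series $\Delta\cdot\sum_d\langle a_1,\dots,a_n\rangle_{g,n,d}\,Q^d$ is a polynomial. Its degree is at most $c\,(2g+n+1)$, with $c$ depending only on $G$, and its value at $Q=1$ is
\[
\chi\bigl(\Mb_{g,n},\lambda_{-1}(\BE^\vee)^r\bigr)\prod_{j=1}^n\chi(G/P_J,a_j).
\]
\end{thmintro}

Now let $\tau=\sum_k t_k\tau_k$, where the $\tau_k \in K(X)$ are finitely many classes and the $t_k$ are formal variables. Let $QK(X)_\tau$ be the big quantum $K$-ring at $\tau$; the small ring is the case $\tau=0$. We call a series \emph{$\pi$-finite} if, for each $\beta$ and each monomial in the $t_k$, it involves only finitely many $Q^\gamma$ with $\pi_*\gamma=\beta$.

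\begin{thmintro}[Functoriality]\label{thm:3}
The $\pi$-finite series form a subring of $QK(X)_\tau$. The assignment
\[
a\,Q^\gamma \longmapsto (\pi_*a)\,Q^{\pi_*\gamma}
\]
is a surjective ring homomorphism from this subring onto $QK(Y)_{\pi_*\tau}$.
\end{thmintro}

\begin{rem*}
For $\tau=0$, the case that $Y$ is a point recovers the finiteness theorem of \cite{ACT,Ka1} and the theorem of \cite{BCLM}. The case $G/B \to G/P_J$ recovers that of \cite{Ka2}. None of these results is used below. We know of no earlier version of Theorems~\ref{thm:1} and \ref{thm:2} for general $G/P_J$ in positive genus, or of any of the three theorems over an arbitrary base. Theorem~\ref{thm:1} does not determine the invariants of small degree, and its bound is not optimal (see Appendix~\ref{sec:ex}).
\end{rem*}

We now outline the proof. A $G$-bundle $\CE$ on a prestable curve $C$ has a proper space of stable sections of $\CE/P_J \to C$. This space may be very singular. However, as $C$ and $\CE$ vary, these spaces form a \emph{smooth} stack $\FS_d$. It maps to the smooth stack $\FB^J_d$ of pointed curves carrying a $G$-bundle with reductions to $P_J$ at the marked points, and $\Phi_\gamma$ is a derived base change of this map $p$. In this way Theorem~\ref{thm:1} is reduced to a statement in which $Y$ does not appear.

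\begin{thmintro}[= Theorem~\ref{thm:univ}]\label{thm:4}
If $d$ is $(2g+n)$-positive, then $R^kp_*\CO_{\FS_d}\cong\Lambda^k\bigl((\BE^\vee)^{\oplus r}\bigr)$ on $\FB^J_d$ for all $k \ge 0$.
\end{thmintro}

By theorems of Koll\'ar, it is enough to study a general fiber of $p$. We show that all its holomorphic forms come from $r$ copies of the Jacobian of $C$. The main point is that the $\BP^1$-fibrations of $G/B$ induce a bracket-generating distribution on the space of sections.

Several ingredients have precedents. Koll\'ar's theorems were brought into quantum $K$-theory by Buch and Mihalcea \cite{BuM}, and the link between finiteness and Gromov--Witten varieties of large degree comes from \cite{BCMP1,BCMP2}. Comparing virtual classes through a universal morphism is the method of Costello \cite{Co}; see also \cite{Ma,CHL}. For $J=\emptyset$ and a fixed smooth curve, $\FS_d$ is the resolution of Drinfeld's compactification studied by Campbell \cite{Ca}. Abel maps on spaces of sections were studied by de Jong--He--Starr \cite{dJHS} and Zhu \cite{Zh}, who proved that their general fibers are rationally connected for suitable sequences of degrees. Our Proposition~\ref{prop:fiber} has a weaker, cohomological conclusion, but it holds in an explicit range and allows point conditions. For the quantum cohomology of projective bundles, see Iritani and Koto \cite{IK}.

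The plan of the paper is as follows. Section~\ref{sec:pre} fixes notation and recalls Koll\'ar's theorems. In Section~\ref{sec:univ}, we construct $\FS_d$ and deduce Theorem~\ref{thm:1} from Theorem~\ref{thm:4}. Section~\ref{sec:sec} treats sections over a smooth curve, and Section~\ref{sec:prf} completes the proof of Theorem~\ref{thm:4}. Theorems~\ref{thm:2} and \ref{thm:3} are proved in Section~\ref{sec:app}. Appendix~\ref{sec:ex} contains examples in genus one.

\section{Preliminaries.}\label{sec:pre}

\subsection{Basic notation.}\label{subsec:not}
Let $\Fg$ be the Lie algebra of $G$, and let $\varpi_i$ be the fundamental weights. Let $\rho_J$ be the half-sum of the positive roots in the span of the $\alpha_j$, $j\in J$.

The \emph{degree} of a $P_J$-bundle on a prestable curve is the image $d$ of the fundamental class in
\[
H_2(BP_J,\BZ)=\pi_1(P_J)=X_*(T)\Big/\sum_{j\in J}\BZ\alpha_j^\vee .
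\]
We choose the sign so that the line bundle associated to a character $\lambda$ has degree $-\langle\lambda,d\rangle$. The degree is locally constant in families. On a smooth curve, the stack of $P_J$-bundles of a given degree is smooth and irreducible.

Since $X=Y\times_{BG}BP_J$, each $\gamma\in H_2(X,\BZ)$ has a degree $d(\gamma)$. The Schubert line $\ell_i$ in a fiber has degree $\alpha_i^\vee$. The sequence
\[
H_2(G/P_J,\BZ)\to H_2(X,\BZ)\to H_2(Y,\BZ)\to 0
\]
is exact. Hence the classes over a given $\beta$ form a coset of $\bigoplus_{i\notin J}\BZ\ell_i$, and they are distinguished by their degrees.

\subsection{Quantum $K$-theory.}
We write $K(X)$ for the equivariant Grothendieck group with rational coefficients. Let $\FM$ be the stack of $n$-pointed prestable curves of genus $g$. The stack $\Mb_{g,n}(X,\gamma)$ is the truncation of an open substack $\mathbb{R}\Mb_{g,n}(X,\gamma)$ of the derived mapping stack $\RMap(C,X)$ over $\FM$ \cite{STV}. Lee's class $[\CO^{\vir}]$ is the alternating sum of the homology sheaves of its structure sheaf \cite{Le,CK,MR}. We set
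\[
\langle a_1,\dots,a_n\rangle^X_{g,n,\gamma}:=\chi\Bigl(\Mb_{g,n}(X,\gamma),\,[\CO^{\vir}]\cdot\prod_j\ev_j^*a_j\Bigr).
\]

The elements of $QK(X)_\tau$ are formal series in the $t_k$ and in the $Q^\gamma$, for effective $\gamma$, with coefficients in $K(X)$. Define
\[
\SF^X(a,b):=\sum_{\gamma,\,m\ge0}\frac{Q^\gamma}{m!}\,(\ev_1)_*\Bigl([\CO^{\vir}_{\Mb_{0,m+3}(X,\gamma)}]\cdot\ev_2^*a\cdot\ev_3^*b\cdot\prod_{j>3}\ev_j^*\tau\Bigr),
\qquad \SG^X(a):=\SF^X(a,1).
\]
The operator $\SG^X$ has constant term the identity, and $\chi(X,\SG^X(a)\,b)$ is the quantum metric. The Givental--Lee product is characterized by
\begin{equation}\label{eq:prod}
\SG^X(a\star b)=\SF^X(a,b).
\end{equation}

\subsection{Higher direct images of structure sheaves.}
In this subsection, all varieties are smooth, connected, and quasi-projective, and all morphisms are projective and surjective.

\begin{thm}[{\cite[Theorem 2.1]{Ko1}, \cite[Theorem 2.6]{Ko2}}]\label{thm:Ko}
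Let $f:Z\to S$ be a morphism.
\begin{enumerate}
\item The sheaves $R^kf_*\omega_Z$ are torsion-free.
\item Assume that $f$ is smooth over the complement of a simple normal crossing divisor, and that $R^kf_*\BC$ has unipotent local monodromies. Then $R^kf_*\CO_Z$ is the graded piece $\mathrm{Gr}^0_F$ of Deligne's canonical extension of this variation of Hodge structure.
\end{enumerate}
\end{thm}

These are stated in \cite{Ko1,Ko2} for projective $S$; the form above follows by compactifying. We will use the following standard consequence.

\begin{lem}\label{lem:Ko}
Let $Z\xrightarrow{h}A\xrightarrow{f}S$ be morphisms.
\begin{enumerate}
\item The map $\CO_A\to Rh_*\CO_Z$ is the inclusion of a direct summand.
\item If $R^kf_*\CO_A\to R^k(fh)_*\CO_Z$ is an isomorphism at the generic point of $S$ for all $k$, then it is an isomorphism for all $k$.
\item If the general fiber of $h$ is a rational variety, then $Rh_*\CO_Z=\CO_A$.
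\end{enumerate}
\end{lem}

\begin{proof}
Choose a smooth subvariety $Z'\subset Z$ that is generically finite and surjective over $A$. The ramification section and the trace give a composite
\[
\CO_A\to Rh_*\CO_Z\to Rh_*\CO_{Z'}\to Rh_*\omega_{Z'/A}\to\CO_A,
\]
which is multiplication by the degree of $Z'$ over $A$. This proves (1).

Thus $R(fh)_*\CO_Z=Rf_*\CO_A\oplus\mathcal{N}$ for some complex $\mathcal N$. In (2), the complex $\mathcal{N}$ is generically zero. Its Grothendieck dual is a direct summand of a shift of $R(fh)_*\omega_Z$, and so it vanishes by Theorem~\ref{thm:Ko}\,(1). Part (3) is the case $S=A$ of (2).
\end{proof}

For an irreducible variety $Z$, let $\Omega(Z)$ be the graded algebra of holomorphic forms on a smooth projective model $\overline Z$. These forms are closed, and $\Omega(Z)$ is the complex conjugate of $H^\bullet(\overline Z,\CO)$. Pull-back along a dominant rational map is injective. It is bijective if the general fiber is rational, by Lemma~\ref{lem:Ko}\,(3).

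\section{The universal space of stable sections.}\label{sec:univ}

\subsection{Stable sections.}
A \emph{contraction} is a morphism $c:C'\to C$ of $n$-pointed prestable curves that respects the markings and satisfies $Rc_*\CO_{C'}=\CO_C$. Let $\FM'$ be the stack of contractions in genus $g$.

The map $\FM'\to\FM$, $c\mapsto C'$, is \'etale. Indeed, since $R^1c_*\CO_{C'}=0$, an infinitesimal deformation of $C'$ extends uniquely to one of $c$, by pushing forward its structure sheaf. Also, $R\Gamma(C',c^*V)=R\Gamma(C,V)$ for every vector bundle $V$ on $C$. Comparing tangent complexes, we see that over $\FM'$,
\begin{equation}\label{eq:etale}
\Bun_G(C)\to\Bun_G(C')\quad\text{and}\quad\RMap(C,Y)\to\RMap(C',Y)\quad\text{are \'etale.}
\end{equation}
If $u:C\to Y$ is a stable map and $c$ is a contraction, then $u$ is the stabilization of $u\circ c$. Conversely, every stabilization is a contraction (see \cite{BeM}).

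Let $\CE$ be a $G$-bundle on $C\in\FM$. A \emph{stable section} of $\CE/P_J$ is a stable map $C'\to\CE/P_J$ whose composite with the projection to $C$ is a contraction. It determines a $P_J$-bundle on $C'$, and hence it has a degree. For $d\in\pi_1(P_J)$, we define three stacks:
\begin{itemize}
\item $\FB_d$ parametrizes curves $(C,p_1,\dots,p_n)\in\FM$ with a $G$-bundle $\CE$ whose degree is the image of $d$ in $\pi_1(G)$;
\item $\FB^J_d$ parametrizes the same data together with a point $y\in\prod_j(\CE/P_J)_{p_j}$;
\item $\FS_d$ parametrizes points of $\FB_d$ together with a stable section of degree $d$.
\end{itemize}
Evaluation at the markings defines $p:\FS_d\to\FB^J_d$. Let $\FS_d^\circ\subset\FS_d$ be the locus where $C'$ is smooth, so that $C'=C$.

By a \emph{chart} we mean a smooth morphism $S\to\FB_d^J$ from a connected affine scheme over which the curve is projective. Charts cover $\FB^J_d$. We write $\FS_S$ for the base change of $\FS_d$ to $S$.

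\begin{lem}\label{lem:S}
The stacks $\FB_d$, $\FB^J_d$, and $\FS_d$ are smooth and irreducible. For each chart $S$, the stack $\FS_S$ is Deligne--Mumford and proper over $S$, and its coarse space is projective over $S$.
\end{lem}

\begin{proof}
The stack $\FS_d$ is open in the fiber product $\Bun_{P_J}(C')\times_{\Bun_G(C')}\Bun_G(C)$, formed over $\FM'$. Bundles on curves are unobstructed. Hence, by \eqref{eq:etale}, the map $\FS_d\to\FM$ that records $C'$ is smooth. So $\FS_d$ is smooth and $\FS^\circ_d$ is dense in it. The latter is the stack of smooth pointed curves with a $P_J$-bundle of degree $d$, which is irreducible. The same argument applies to $\FB_d$ and $\FB_d^J$.

Over $S$, choose closed embeddings $C\subset\BP^N\times S$ and $\CE/P_J\subset C\times\BP^M$. By the description of stabilization above, $\FS_S$ is a closed substack of
\[
\Mb_{g,n}(\BP^N\times\BP^M,(a,b))\times_{\Mb_{g,n}(\BP^N,a)}S
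\]
for suitable $a$ and $b$. This proves the lemma.
\end{proof}

\begin{rem}\label{rem:dom}
If $p$ is dominant, then every component of $\FS_S$ surjects onto $S$. Indeed, the locus where $p$ is smooth is then open and dense in $\FS_d$, and so its preimage is dense in $\FS_S$.
\end{rem}

\begin{thm}\label{thm:univ}
If $d$ is $(2g+n)$-positive, then $R^kp_*\CO_{\FS_d}\cong\Lambda^k\bigl((\BE^\vee)^{\oplus r}\bigr)$ for all $k\ge0$.
\end{thm}

The proof occupies Sections~\ref{sec:sec} and \ref{sec:prf}.

\subsection{Proof of Theorem~\ref{thm:1}.}
Set $d=d(\gamma)$. Pulling back $E$ defines a morphism $\mathbb{R}\Mb_{g,n}(Y,\beta)\to\FB_d$. We claim that
\begin{equation}\label{eq:cart}
\mathbb{R}\Mb_{g,n}(Y,\beta)\times_{\FB_d}\FS_d\ \cong\ \mathbb{R}\Mb_{g,n}(X,\gamma).
\end{equation}
The left-hand side is open in $\RMap(C,Y)\times_{\Bun_G(C')}\Bun_{P_J}(C')$, formed over $\FM'$. By \eqref{eq:etale}, this stack is \'etale over
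\[
\RMap(C',Y)\times_{\Bun_G(C')}\Bun_{P_J}(C')=\RMap(C',X).
\]
Since $\FM'\to\FM$ is \'etale, we obtain an \'etale morphism from the left-hand side of \eqref{eq:cart} to the derived stack of prestable maps to $X$.

Its image consists of stable maps. To see this, consider a component of $C'$ that is contracted in $X$. If $c$ contracts it, then it is stable because the section is stable. Otherwise it lies over a component of $C$ that is contracted in $Y$, and it has the same geometric genus and at least as many special points.

Conversely, a stable map $f:C'\to X$ of class $\gamma$ comes from a point of the left-hand side that is unique up to unique isomorphism, namely the one given by the stabilization of $\pi\circ f$. An \'etale morphism that is an equivalence on geometric points is an isomorphism. This proves \eqref{eq:cart}.

Let $\mathbb{R}\Nb:=\mathbb{R}\Mb_{g,n}(Y,\beta)\times_{\FB_d}\FB^J_d$. Its truncation is $\Nb_{g,n,\beta}$, and its structure sheaf represents $[\CO^{\vir}_{\Nb_{g,n,\beta}}]$. By \eqref{eq:cart}, the derived enhancement of $\Phi_\gamma$ is the base change of $p$ to $\mathbb{R}\Nb$. Since $p$ is proper and of Deligne--Mumford type, $Rp_*$ commutes with derived base change \cite[Corollary 1.4.5]{DG}.

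Hence the direct image of the structure sheaf of $\mathbb{R}\Mb_{g,n}(X,\gamma)$ is the pull-back of $Rp_*\CO_{\FS_d}$. By Theorem~\ref{thm:univ}, it has a finite filtration with graded pieces $\Lambda^k((\BE^\vee)^{\oplus r})\otimes\CO_{\mathbb{R}\Nb}[-k]$. The map $\mathbb{R}\Nb\to\FB^J_d$ factors through the quotient by the torus, so this filtration is equivariant. Taking classes gives \eqref{eq:main}, and the projection formula gives \eqref{eq:inv}. \qed

\section{Spaces of sections over a smooth curve.}\label{sec:sec}

Let $d$ be $(2g+n)$-positive, and fix a representative $\tilde d$ with $\langle\alpha_i,\tilde d\rangle>2g+n$ for all $i\in I$. For $(C,p_1,\dots,p_n,\CE)\in\FB_d$ with $C$ smooth, we use the following notation:
\begin{itemize}
\item $Z$ is the space of sections of $\CE/B$ of degree $\tilde d$;
\item $Z^J$ is the space of sections of $\CE/P_J$ of degree $d$;
\item $Z^J_y\subset Z^J$ is the locus of sections with prescribed values $y$ at the markings.
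\end{itemize}
Fix a basis of the character group of $P_J$. The associated line bundles define the \emph{Abel map} $Z^J\to A$, where $A$ is a product of $r$ connected components of $\Pic(C)$. The goal of this section is the following.

\begin{prop}\label{prop:fiber}
For a dense set of points of $\FB^J_d$, the space $Z^J_y$ is nonempty and irreducible, and the Abel map induces an isomorphism $\Omega(A)\to\Omega(Z^J_y)$.
\end{prop}

For $\sigma\in Z$ and a positive root $\alpha$, let $L_\alpha$ be the line bundle on $C$ associated to the character $-\alpha$ of $B$. We write $L_i:=L_{\alpha_i}$. We have $\deg L_\alpha=\langle\alpha,\tilde d\rangle>2g$, so $H^1(L_\alpha)=0$. The pull-back by $\sigma$ of the vertical tangent bundle is filtered by the $L_\alpha$. Hence $\FS^\circ_{\tilde d}\to\FB_d$ is smooth, and in particular $Z$ is smooth. For the same reason, $\FS^\circ_{\tilde d}\to\FS^\circ_d$ is smooth.

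\subsection{Irreducibility.}
Results like the next one appear in \cite{Ho}. Our proof adapts the fixed-point argument of \cite{KP}.

\begin{lem}\label{lem:irr}
For general $(C,\CE)$, the space $Z$ is nonempty and irreducible.
\end{lem}

\begin{proof}
We may assume that $n=0$ and $J=\emptyset$. Fix a smooth curve $C$ and a point $x\in C$ with local coordinate $z$. Let $\CE_0$ be glued from the trivial bundles on $C\setminus\{x\}$ and near $x$ by the cocharacter $z^{\tilde d}$. We choose the sign so that the constant section $B/B$ has $L_\alpha=\CO(\langle\alpha,\tilde d\rangle x)$. This section has degree $\tilde d$, and $p$ is smooth at it. Since $\tilde d$ is dominant, the constant action of the opposite Borel subgroup $B^-$ over $C\setminus\{x\}$ extends to $\CE_0$.

We claim that the fiber of $p$ over $(C,\CE_0)$ is connected. By Borel's theorem, each connected component of its coarse space contains a $B^-$-fixed point. Such a stable section consists of the unique $B^-$-fixed section $\sigma_-$ together with rational trees in the fibers.

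The space $\Mb_{0,1}(G/B,e)$ is connected for each degree $e$ \cite{KP}. So are the fibers of its evaluation map, since $G/B$ is simply connected. Therefore each tree can be deformed, keeping its point of attachment, to a line or to a contracted component carrying several lines. The resulting stable section is a limit of combs, each formed by $\sigma_-$ and lines attached at distinct points. There is exactly one line of class $\alpha_i^\vee$ through each point of $G/B$, and the number of lines of each class is determined by $\tilde d$. So these combs are parametrized by a connected configuration space. The claim follows.

Since $p$ is smooth at some point of this fiber, there is a chart $S$ through $(C,\CE_0)$ over which $p$ has a section. By Remark~\ref{rem:dom} and the claim, the smooth stack $\FS_S$ is connected. Its Stein factorization is then an integral finite cover of $S$ with a section, and so it equals $S$. Thus the general fiber of $p$ is smooth and connected, and $Z$ is a nonempty open subset of it.
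\end{proof}

\subsection{The $\BP^1$-fibrations.}
For $\sigma\in Z$ and $i\in I$, the fibers of $\CE/B\to\CE/P_{\{i\}}$ that meet $\sigma$ form a $\BP^1$-bundle over $C$ with a section. We write it as the bundle $\BP(V_i)$ of lines in an extension
\[
0\to\CO_C\to V_i\to L_i\to0 .
\]
Set $\Sigma:=p_1+\dots+p_n$, and let $V_i'\subset V_i$ be the preimage of $L_i(-\Sigma)$. We call $\sigma$ \emph{good} if $H^1(V_i')=0$ for all $i$.

\begin{lem}\label{lem:good}
The good sections form a dense open substack of $\FS^\circ_{\tilde d}$.
\end{lem}

\begin{proof}
The condition is open. By irreducibility, it suffices to satisfy it for one $i$ at a time. Choose disjoint general effective divisors $\Sigma_1$ and $\Sigma_2$, each of degree at least $g$, whose degrees add up to $\langle\alpha_i,\tilde d\rangle-n$. Set $L:=\CO(\Sigma_1+\Sigma_2+\Sigma)$. Then $\CO(\Sigma_1)\oplus\CO(\Sigma_2)$ is an extension of $L(-\Sigma)$ by $\CO_C$ with no $H^1$. Its class lifts along the surjection $H^1(L^{-1})\to H^1(L^{-1}(\Sigma))$.

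Since $G$ is adjoint, there is a $T$-bundle of degree $\tilde d$ with $L_i=L$. The lifted class extends it to a bundle for the group generated by $T$ and the root subgroup of $\alpha_i$. The induced $B$-bundle satisfies $H^1(V_i')=0$.
\end{proof}

From now on, $(C,p_1,\dots,p_n,\CE)$ is general. Then $Z$ is irreducible, and its good locus $Z^\circ$ is dense. Moreover, $Z\to Z^J$ has dense image, because the image of $\FS^\circ_{\tilde d}$ is open and dense in $\FS^\circ_d$.

The bundle $\CE$ is trivial at the generic point of $C$. Hence there is a line bundle $\CL_i$ on $\CE/B$, pulled back from $\CE/P_{I\setminus\{i\}}$, that has degree $1$ on lines of class $\alpha_i^\vee$. Define
\[
\ab_i:Z\to A_i,\qquad\sigma\mapsto\sigma^*\CL_i,
\]
where $A_i$ is the appropriate component of $\Pic(C)$. For $i\notin J$, this map factors through $Z^J$. The Abel map of $Z^J$ is $(\ab_i)_{i\notin J}$ followed by an isogeny, up to translation. So we may identify $\Omega(A)$ with $\Omega(\prod_{i\notin J}A_i)$.

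Let $Z_i$ be the image of $Z$ in the space of sections of $\CE/P_{\{i\}}$; it is open and smooth. Set
\[
\Pi:=\prod_j(\CE/B)_{p_j},\qquad\Pi_i:=\prod_j(\CE/P_{\{i\}})_{p_j}.
\]

\begin{lem}\label{lem:P1}
The morphisms
\[
Z^\circ\to Z_i\times A_i\qquad\text{and}\qquad Z^\circ\to(Z_i\times_{\Pi_i}\Pi)\times A_i
\]
are smooth, and their nonempty fibers are open subsets of projective spaces.
\end{lem}

\begin{proof}
The map $Z\to Z_i$ is smooth. Its fiber through $\sigma$ parametrizes line subbundles $M\subset V_i$ of degree $0$, and its tangent space at $\sigma$ is $H^0(L_i)$. On this fiber, $\ab_i$ sends $M$ to $\sigma^*\CL_i\otimes M^{-1}$. So its differential is, up to sign, the connecting map $H^0(L_i)\to H^1(\CO_C)$.

If $H^1(V_i')=0$, then $H^1(L_i(-\Sigma))=0$, and $H^0(L_i(-\Sigma))\to H^1(\CO_C)$ is surjective. Hence $H^0(L_i)\to H^0(L_i|_\Sigma)\oplus H^1(\CO_C)$ is surjective, and both morphisms are smooth. Their fibers through $\sigma$ are open in $\BP(H^0(V_i))$ and $\BP(H^0(V_i'))$, respectively.
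\end{proof}

\subsection{Holomorphic forms.}

\begin{lem}\label{lem:bracket}
Let $\omega$ be a closed form of positive degree on $Z^\circ$. Assume that, for all $\sigma$ and $i$, the interior product of $\omega$ with every vector of $H^0(L_i)\subset T_\sigma Z$ is zero. Then $\omega=0$.
\end{lem}

\begin{proof}
Let $D_k\subset T_{G/B}$ be the $G$-invariant subbundle whose fiber at $B/B$ is spanned by the $\Fg_{-\alpha}$ with $\alpha$ of height at most $k$. The quotient $D_k/D_{k-1}$ is the direct sum of the line bundles attached to the roots of height $k$. Identify the big cell with the unipotent radical of $B^-$. There, $D_k$ is spanned by left-invariant vector fields. So the Lie bracket induces an $\CO$-bilinear map
\[
b:D_1\times D_k\to D_{k+1}/D_k\subset T_{G/B}/D_k,
\]
which is given on fibers by the bracket of $\Fg$.

By $G$-invariance, $D_k$ and $b$ are also defined on the vertical tangent bundle of $\CE/B$. The spaces $H^0(C,\sigma^*D_k)$ form a subbundle $\CD_k\subset T_Z$. The fiber of $\CD_k/\CD_{k-1}$ is the sum of the $H^0(L_\alpha)$ over the roots $\alpha$ of height $k$.

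Let $u$ and $v$ be local sections of $\CD_1$ and $\CD_k$. For $x\in C$, let $e_x:Z\to(\CE/B)_x$ be evaluation, and let $\theta$ be a local $1$-form on $(\CE/B)_x$ that annihilates $D_k$. Then $e_x^*\theta$ annihilates $u$ and $v$, and so
\[
\theta\bigl([u,v](x)\bigr)=-d\theta\bigl(u(x),v(x)\bigr)=\theta\bigl(b(u(x),v(x))\bigr).
\]
Thus $[u,v]$ lies in $\CD_{k+1}$, and its class modulo $\CD_k$ is obtained by applying $b$ pointwise on $C$.

Every root of height $k+1$ is a sum $\alpha_i+\alpha$ with $[\Fg_{-\alpha_i},\Fg_{-\alpha}]\ne0$. The multiplication map
\[
H^0(L_i)\otimes H^0(L_\alpha)\to H^0(L_{\alpha_i+\alpha})
\]
is surjective, because both line bundles have degree at least $2g+1$ \cite[Theorem 6]{Mu}. Hence the brackets $[u,v]$ span $\CD_{k+1}/\CD_k$.

Since $\omega$ is closed, Cartan's formula shows that $\iota_u\omega=\iota_v\omega=0$ implies $\iota_{[u,v]}\omega=0$. By induction, $\omega$ is annihilated by every $\CD_k$. As $\CD_k=T_Z$ for large $k$, we obtain $\omega=0$.
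\end{proof}

\begin{lem}\label{lem:forms}
The pull-back maps $\Omega(\prod_{i\in I}A_i)\to\Omega(Z)$ and $\Omega(A)\to\Omega(Z^J)$ are isomorphisms.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:P1}, we have $\Omega(Z)=\Omega(Z_i\times A_i)$ for each $i$. An element $\xi\in H^1(\CO_C)$ is a translation-invariant vector field on $A_i$. Interior product with it defines an operator $\iota_{i,\xi}$ on $\Omega(Z)$. For $\sigma\in Z^\circ$ there is a vector $v\in H^0(L_i)$ with $d\ab_i(v)=\xi$, and for any such $v$,
\begin{equation}\label{eq:iota}
(\iota_{i,\xi}\,\omega)(\sigma)=\iota_v\bigl(\omega(\sigma)\bigr).
\end{equation}
It follows that all the operators $\iota_{i,\xi}$ anticommute. For $j\ne i$, the map $\ab_j$ factors through $Z_i$. So, for a $1$-form $\eta\in\Omega(A_j)$, the anticommutator of $\iota_{i,\xi}$ with multiplication by $\ab_j^*\eta$ is $\delta_{ij}\,\eta(\xi)$.

Thus $\Omega(Z)$ is a module over the Clifford algebra of the direct sum of $H^1(\CO_C)^{\oplus I}$ and its dual. Therefore
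\[
\Omega(Z)=\Omega\Bigl(\prod_{i\in I}A_i\Bigr)\otimes\Omega_0,\qquad\text{where }\ \Omega_0:=\bigcap_{i,\xi}\ker\iota_{i,\xi}.
\]
By \eqref{eq:iota} and Lemma~\ref{lem:bracket}, we have $\Omega_0=\BC$. This proves the first assertion.

The algebra $\Omega(Z^J)$ injects into $\Omega(Z)$. By \eqref{eq:iota}, its image is killed by the $\iota_{j,\xi}$ with $j\in J$, and so it lies in $\Omega(\prod_{i\notin J}A_i)$. The opposite inclusion holds because $\ab_i$ factors through $Z^J$ for $i\notin J$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:fiber}.}
Set $\Pi^J:=\prod_j(\CE/P_J)_{p_j}$. Choose smooth projective models $\overline Z$, $\overline Z_i$, and $\overline Z{}^J$ on which all the maps above are morphisms. Let $\ev:\overline Z\to\Pi$ and $\ev^J:\overline Z{}^J\to\Pi^J$ be the evaluation maps.

We first show that $\CH:=R^k\ev_*\CO_{\overline Z}$ is a trivial vector bundle. By Lemmas~\ref{lem:P1} and \ref{lem:Ko}\,(3), the derived direct image of $\CO_{\overline Z}$ on the smooth variety $(\overline Z_i\times_{\Pi_i}\Pi)\times A_i$ is the structure sheaf. By flat base change, $\CH$ is therefore pulled back from $\Pi_i$, for every $i\in I$.

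Let $(i_1,\dots,i_l)$ be a reduced word for the longest element of the Weyl group. Consider the Bott--Samelson variety of sequences $(y_0,\dots,y_l)$ in $\Pi$ such that $y_0$ is fixed and $y_{s-1}$, $y_s$ have the same image in $\Pi_{i_s}$. Let $m_s$ be the projection to $y_s$. Then $m_s^*\CH\cong m_{s-1}^*\CH$ for all $s$, and so $m_l^*\CH$ is a trivial bundle. Since $m_l$ is surjective, $\CH$ has constant fiber dimension and is locally free. Since $m_l$ is birational, $\CH=m_{l*}m_l^*\CH$ is trivial.

The fibers of $\Pi\to\Pi^J$ are flag manifolds. So the higher direct images of $\CO_{\overline Z}$ on $\Pi^J$ are trivial bundles as well. By Lemma~\ref{lem:Ko}\,(1), the sheaves $R^k\ev^J_*\CO_{\overline Z{}^J}$ are direct summands of them, and hence they are also trivial. As $H^{>0}(\Pi^J,\CO)=0$, the Leray spectral sequence gives
\[
R^k\ev^J_*\CO_{\overline Z{}^J}=H^k(\overline Z{}^J,\CO)\otimes\CO_{\Pi^J}.
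\]
Thus restriction to a general fiber of $\ev^J$ is an isomorphism on $H^k(\CO)$ for all $k$. The case $k=0$ shows that this fiber is nonempty and connected. It is a smooth projective model of $Z^J_y$. The proposition now follows from Lemma~\ref{lem:forms}. \qed

\section{Proof of Theorem~\ref{thm:univ}.}\label{sec:prf}

Let $S$ be a chart, and let $S^\circ\subset S$ be the locus of smooth curves. Since $S\to\FM$ is smooth, the total space of the curve $C_S\to S$ is smooth, and $S\setminus S^\circ$ is a normal crossing divisor. Working \'etale locally, we may assume that it has simple normal crossings.

The targets of the Abel maps form a smooth projective family over $S^\circ$. Extend it to a projective morphism $f:\mathcal{A}\to S$ with $\mathcal{A}$ smooth. Over $S^\circ$, the variation of Hodge structure $R^kf_*\BC$ is the $k$-th exterior power of the sum of $r$ copies of $H^1(C_s,\BC)$. The local monodromies are unipotent, by the Picard--Lefschetz formula. Hence the canonical extension, with its Hodge filtration, commutes with direct sums and exterior powers. Applying Theorem~\ref{thm:Ko}\,(2) to both $f$ and $C_S\to S$, we obtain
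\begin{equation}\label{eq:A}
R^kf_*\CO_{\mathcal{A}}\cong\Lambda^k\bigl((\BE^\vee)^{\oplus r}\bigr),
\end{equation}
extending the canonical isomorphism over $S^\circ$.

By Proposition~\ref{prop:fiber} and Remark~\ref{rem:dom}, the stack $\FS_S$ is irreducible and surjects onto $S$. Its coarse space is projective over $S$ and has quotient singularities, which are rational. Choose a projective resolution $\mathcal{Z}$ of the coarse space on which the Abel map extends to a morphism $h:\mathcal{Z}\to\mathcal{A}$. Then
\[
R^kp_*\CO_{\FS_S}=R^k(fh)_*\CO_{\mathcal{Z}}.
\]

For $s$ in a dense open subset of $S$, the fiber $\mathcal{Z}_s$ is a smooth projective model of $Z^J_y$, and cohomology commutes with base change at $s$. By Proposition~\ref{prop:fiber}, there is such an $s$ for which $H^k(\mathcal{A}_s,\CO)\to H^k(\mathcal{Z}_s,\CO)$ is an isomorphism for all $k$. Hence
\[
h^*:R^kf_*\CO_{\mathcal{A}}\to R^k(fh)_*\CO_{\mathcal{Z}}
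\]
is generically an isomorphism. The case $k=rg$ shows that $h$ is surjective. By Lemma~\ref{lem:Ko}\,(2), $h^*$ is an isomorphism on all of $S$.

Together with \eqref{eq:A}, this gives the required isomorphism on $S$. At a general point it is pull-back along the Abel map, which depends on neither $\mathcal{A}$ nor $\mathcal{Z}$. So the isomorphisms on two charts agree on a dense open subset of their overlap. Being maps of vector bundles, they agree everywhere, and they descend to $\FB^J_d$. This completes the proof of Theorem~\ref{thm:univ}. \qed

\section{Proofs of Theorems~\ref{thm:2} and \ref{thm:3}.}\label{sec:app}

For $i\notin J$, set $X_i:=E/P_{J\cup\{i\}}$. The projection $\pi_i:X\to X_i$ is again a flag bundle, for the adjoint group of the Levi subgroup of $P_{J\cup\{i\}}$. Its fibers have Picard rank one, with line class $\ell_i$. Set $\varphi_i:=2\rho_{J\cup\{i\}}-2\rho_J$. This is a character of $P_J$, and
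\[
\varphi_i=\sum_{j\in J\cup\{i\}}b_j\alpha_j,\qquad b_j\ge0,\quad b_i>0.
\]
The number $\langle\varphi_i,d(\gamma)\rangle$ is the degree of the relative tangent bundle of $\pi_i$ on $\gamma$. It is positive for $\gamma=\ell_i$.

\subsection{Finiteness.}

\begin{lem}\label{lem:pos}
There is a constant $c_1$, depending only on $G$, with the following property. If $m\ge0$ and $\langle\varphi_i,d(\gamma)\rangle>c_1(m+1)$, then the degree of $\gamma$ with respect to $\pi_i$ is $m$-positive.
\end{lem}

\begin{proof}
Let $e$ be the determinant of the Cartan matrix of $J$. By adding coroots of $J$ to a representative $\tilde d$, we can change the numbers $\langle\alpha_j,\tilde d\rangle$, $j\in J$, independently by multiples of $e$. So we may assume that they all lie in the interval $(m,m+e]$. If $\langle\varphi_i,\tilde d\rangle>(m+e)\sum_jb_j$, then $\langle\alpha_i,\tilde d\rangle>m$ as well.
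\end{proof}

Fix $g$, $n$, and $\beta$. For $\gamma$ over $\beta$, set $O_\gamma:=(\Phi_\gamma)_*[\CO^{\vir}]$. Theorem~\ref{thm:2} follows from the next proposition by the projection formula.

\begin{prop}\label{prop:fin}
Write $\Delta\cdot\sum_\gamma O_\gamma Q^\gamma=\sum_\gamma O'_\gamma Q^\gamma$. Only finitely many $O'_\gamma$ are nonzero, and
\[
\sum_\gamma O'_\gamma=\lambda_{-1}(\BE^\vee)^r\cdot[\CO^{\vir}_{\Nb_{g,n,\beta}}].
\]
If $O'_\gamma\ne0$, then $\langle\varpi_i,d(\gamma)\rangle\le c_2(2g+n+1)$ for all $i\notin J$, with $c_2$ depending only on $G$.
\end{prop}

\begin{proof}
Set $m:=2g+n$. The morphism $\Phi_\gamma$ factors through $\Mb_{g,n}(X_i,\pi_{i*}\gamma)\times_{X_i^n}X^n$, and this space is the same for $\gamma$ and $\gamma+\ell_i$. By Lemma~\ref{lem:pos} and Theorem~\ref{thm:1}, applied to $\pi_i$, we obtain
\[
O_{\gamma+\ell_i}=O_\gamma\qquad\text{whenever }\ \langle\varphi_i,d(\gamma)\rangle>c_1(m+1).
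\]
Now $O'_\gamma$ is the alternating sum of the $O_{\gamma-\ell}$, where $\ell$ runs over the sums of distinct line classes. Its terms cancel in pairs if some $\langle\varphi_i,d(\gamma)\rangle$ is large. So there is a constant $c_1'$, depending only on $G$, such that $O'_\gamma\ne0$ implies $\langle\varphi_i,d(\gamma)\rangle\le c_1'(m+1)$ for all $i\notin J$.

Each $\varpi_i$ is a nonnegative combination of simple roots. Averaging over the Weyl group of $J$ fixes $\varpi_i$ for $i\notin J$. It kills $\alpha_j$ for $j\in J$, and it sends $\alpha_j$ to a positive multiple of $\varphi_j$ for $j\notin J$. So $\varpi_i$ is a nonnegative combination of the $\varphi_j$. This gives the upper bound.

For a lower bound, take $N>0$ such that $N\varpi_i$ lies in the root lattice. The line bundle on $X$ associated to $-N\varpi_i$ is a quotient of a vector bundle pulled back from $Y$. So it becomes globally generated after twisting by a line bundle from $Y$. Hence $\langle\varpi_i,d(\gamma)\rangle$ is bounded below on the effective classes over $\beta$. The two bounds give finiteness.

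Finally, dividing by $\Delta$ shows that $O_\gamma$ is the sum of the $O'_{\gamma'}$ with $\gamma-\gamma'\in\sum_i\BZ_{\ge0}\ell_i$. Start from any class over $\beta$, and add a large multiple of the fiber class given by the sum of the positive coroots. For the resulting $\gamma$, this sum includes every nonzero $O'_{\gamma'}$, and $d(\gamma)$ is $m$-positive. Theorem~\ref{thm:1} now gives its value.
\end{proof}

\begin{rem}
For $J=\emptyset$, the maps $\pi_i$ are $\BP^1$-bundles. The same argument then shows that $O'_\gamma=0$ unless $\langle\alpha_i,d(\gamma)\rangle\le2g+n+2$ for all $i\in I$.
\end{rem}

On $\pi$-finite series, let $\spe_\pi$ denote the substitution $Q^\gamma\mapsto Q^{\pi_*\gamma}$. In genus zero the Hodge bundle is zero. So Proposition~\ref{prop:fin} shows that $\Delta\,\SF^X(a,b)$ is $\pi$-finite, and that
\begin{equation}\label{eq:sp}
\spe_\pi\bigl(\Delta\,\SF^X(a,b)\bigr)=\pi^*\SF^Y(\pi_*a,\pi_*b),
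\end{equation}
where $\SF^Y$ is taken at $\pi_*\tau$. Applied to $\pi_i$, this reads
\begin{equation}\label{eq:spi}
\bigl((1-Q_i)\,\SF^X(a,b)\bigr)\big|_{Q_i=1}=\pi_i^*\SF^{X_i}(\pi_{i*}a,\pi_{i*}b).
\end{equation}

\subsection{The quantum metric along the fibers.}
Let $\SG_0$ be the part of $\SG^X$ of degree zero in the $t_k$ that involves only classes with $\pi_*\gamma=0$. It is a power series in the $Q_i$ whose coefficients are operators on $K(X)$. Define $\SG_{0,i}$ in the same way for $X_i\to Y$. By \eqref{eq:spi},
\begin{equation}\label{eq:res}
\bigl((1-Q_i)\,\SG_0\bigr)\big|_{Q_i=1}=\pi_i^*\,\SG_{0,i}\,\pi_{i*}.
\end{equation}

\begin{lem}\label{lem:G0}
The series $\SG_0^{-1}$ is a polynomial in the $Q_i$. Moreover, $\SG_0^{-1}|_{Q_i=1}$ annihilates $\pi_i^*K(X_i)$.
\end{lem}

\begin{proof}
If $\pi_*\gamma=0$, then $\Mb_{0,3}(X,\gamma)=E\times^G\Mb_{0,3}(G/P_J,\gamma)$ is unobstructed. So $\SG_0$ is induced by a series in the convolution algebra $K_G(G/P_J\times G/P_J)$ that does not depend on $E$. This algebra acts faithfully on $K_T(G/P_J)$. Hence, for the first assertion, we may assume that $X=G/P_J$.

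For a Schubert variety $X_w$, the curve neighborhood $\Gamma_d(X_w):=\ev_1(\ev_2^{-1}X_w)$ is a Schubert variety containing $X_w$. By \cite[Proposition 3.2]{BCMP1} and \cite[Theorem 3.1]{BuM},
\[
\SG_0[\CO_{X_w}]=\sum_{d\ge0}Q^d\,[\CO_{\Gamma_d(X_w)}].
\]
Thus $\SG_0$ is given by a triangular matrix $M$ over $\BZ[[Q]]$, the same one equivariantly and non-equivariantly.

We have $\Gamma_d(X_w)=X_w$ if and only if $X_w$ is a union of fibers of $\pi_i$ for each $i$ in the support of $d$. The condition is necessary because $\Gamma_{\ell_i}(X_w)\subset\Gamma_d(X_w)$ and the fibers of $\pi_i$ are connected by chains of lines. It is sufficient because curves of degree $d$ lie in the fibers of $G/P_J\to G/P_{J\cup\operatorname{supp}d}$. It follows that
\[
\det M=\prod_{i\notin J}(1-Q_i)^{-n_i},
\]
where $n_i$ is the number of Schubert varieties in $X_i$. By \eqref{eq:sp}, the matrix $\Delta M$ is polynomial. So $M^{-1}$ can have poles only along the hyperplanes $Q_i=1$.

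Consider the Smith normal form of $M$ over the local ring of such a hyperplane. The pole of $M$ is simple, and its residue has rank $n_i$ by \eqref{eq:res}. So exactly $n_i$ diagonal entries have valuation $-1$, and the others have valuation at least $0$. Since $\det M$ has valuation $-n_i$, the others are units. Hence $M^{-1}$ is regular along $Q_i=1$, and so it is polynomial.

For the second assertion, return to general $X$, and set $Q_i=1$ in the identity $\SG_0^{-1}\cdot(1-Q_i)\SG_0=1-Q_i$. By \eqref{eq:res}, we obtain $\SG_0^{-1}|_{Q_i=1}\,\pi_i^*\,\SG_{0,i}\,\pi_{i*}=0$. Since $\pi_{i*}$ is surjective and $\SG_{0,i}$ is invertible, the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:3}.}
Let $a,b\in K(X)$. By \eqref{eq:sp} and Lemma~\ref{lem:G0}, the series $\Delta\,\SG_0^{-1}\SF^X(a,b)$ is $\pi$-finite. Fix $\beta$, a class over $\beta$, and a monomial in the $t_k$. The corresponding part of this series is then a Laurent polynomial in the $Q_i$. By \eqref{eq:spi} and Lemma~\ref{lem:G0}, it vanishes at $Q_i=1$ for each $i$, and so it is divisible by $\Delta$. Multiplication by $\Delta$ is injective on series whose exponents are bounded below. Therefore $\SG_0^{-1}\SF^X(a,b)$ is itself $\pi$-finite.

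Taking $b=1$, we see that $\SG_0^{-1}\SG^X=1+\mathsf{N}$, where $\mathsf{N}$ preserves $\pi$-finite series. Every term of $\mathsf{N}$ has $\pi_*\gamma\ne0$ or has positive degree in the $t_k$. So only finitely many powers of $\mathsf{N}$ contribute to a given $\beta$ and a given monomial. Hence
\[
a\star b=\sum_{k\ge0}(-\mathsf{N})^k\,\SG_0^{-1}\SF^X(a,b)
\]
is $\pi$-finite. An effective class $\beta$ has only finitely many decompositions into effective classes. It follows that the $\pi$-finite series form a subring.

Now multiply \eqref{eq:prod} by $\Delta$ and apply $\spe_\pi$. Since $\pi_*1=1$, equation \eqref{eq:sp} gives
\[
\pi^*\SG^Y\bigl(\pi_*\spe_\pi(a\star b)\bigr)=\pi^*\SF^Y(\pi_*a,\pi_*b).
\]
We have $\pi_*\pi^*=\mathrm{id}$, so $\pi^*$ is injective. Comparing with \eqref{eq:prod} for $Y$, we obtain
\[
\pi_*\spe_\pi(a\star b)=\pi_*a\star\pi_*b .
\]
The homomorphism is surjective because $\pi_*$ is surjective on $K$-groups and every effective class in $Y$ lifts to an effective class in $X$. This completes the proof of Theorem~\ref{thm:3}. \qed

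\appendix
\section{Examples in genus one.}\label{sec:ex}

Let $Y$ be a point and $g=n=1$. Then $\Mb_{1,1}$ is the weighted projective stack $\BP(4,6)$, with $\BE=\CO(1)$ and canonical bundle $\CO(-10)$. So $\chi(\CO(-k))$ equals $1$ for $k=0$, equals $0$ for $1\le k\le9$, and equals $-1$ for $k=10$. By Theorem~\ref{thm:1}, for every $3$-positive degree $d$,
\[
\langle a\rangle^{G/P_J}_{1,1,d}=
\begin{cases}
\chi(G/P_J,a)&\text{if $G/P_J$ has Picard rank at most $9$},\\
0&\text{if $G/P_J$ has Picard rank $10$}.
\end{cases}
\]

The Hodge factor can be seen directly for $X=\BP^1$ in degree one. The stack $\Mb_{1,0}(\BP^1,1)\cong\Mb_{1,1}\times\BP^1$ is unobstructed. Its universal curve $\Mb_{1,1}(\BP^1,1)$ has two components, $\Mb_{1,2}\times\BP^1$ and $\Mb_{1,1}\times\BP^1\times\BP^1$, which meet along $\Mb_{1,1}\times\BP^1$. Their structure sheaves push forward to $1-[\BE^\vee]$ and $1$ on $\Mb_{1,1}\times\BP^1$, and that of the intersection pushes forward to $1$. The total is $1-[\BE^\vee]$. Thus \eqref{eq:main} holds here, although this degree lies below the bound of Theorem~\ref{thm:1}.

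\end{document}
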